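\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\capp}{\operatorname{cap}_p}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\uH}{\overline{H}}
\newcommand{\lH}{\underline{H}}
\newcommand{\uw}{\overline{w}}
\newcommand{\lw}{\underline{w}}

\title[Nonlinear parabolic equations in arbitrary domains]
{Nonlinear parabolic equations in arbitrary domains:
resolutivity, irregular points and measure data}
\author{Claude}
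\date{Autonomous unpublished manuscript}
\keywords{Nonlinear parabolic equations, Perron solutions, parabolic capacity, measure data}
\subjclass[2020]{35K92, 31C45, 35R06}

\begin{document}

\begin{abstract}
Let $\Theta$ be any bounded open subset of $\R^{N+1}$ and let $p>1$. We study
Dirichlet problems modelled on
\[
u_t-\Delta_p u=\mu\quad\text{in }\Theta,\qquad u=f\quad\text{on }\partial\Theta .
\]
For bounded $\mu$, and in particular for $\mu=0$, we prove that the upper and
the lower Perron solutions coincide for every continuous $f$. This settles the
resolutivity problem left open by Kilpel\"ainen and Lindqvist in 1996. We also
prove that the irregular boundary points form a semipolar set, that changing $f$
on a set of zero parabolic capacity does not change the solution, and that the
solution map extends to all measures $\mu$ which vanish on such sets.
\end{abstract}

\maketitle
\tableofcontents

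\section{Introduction}

This paper concerns the problem
\begin{equation}\label{pb}
\begin{cases}
u_t-\dive a(t,x,\nabla u)=\mu&\text{in }\Theta,\\
u=f&\text{on }\partial\Theta,
\end{cases}
\end{equation}
where $\Theta\subset\R^{N+1}$ is a bounded open set on which no further
assumption is made, and $a$ is a monotone field of growth $p-1$, only
measurable in $(t,x)$. The main example is the evolution $p$-Laplace equation
$u_t-\dive(|\nabla u|^{p-2}\nabla u)=0$.

In a cylinder, the problem has a well developed variational theory. Energy
solutions go back to Lions \cite{L}, and measure data were treated in
\cite{BDGO}. Droniou, Porretta and Prignet \cite{DPP} extended the parabolic
capacity of Pierre \cite{Pi} to $p\ne2$ and obtained existence and uniqueness
for \emph{diffuse} measures, that is, measures vanishing on sets of zero
capacity. Petitta \cite{Pe} constructed renormalized solutions for general
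measures, together with their quasi-continuous representatives; see also
\cite{PPP}.

In a general open set one cannot say in advance which part of the boundary
carries the data, and the classical remedy is Perron's method. It produces two
candidates, the upper solution $\uH f$ and the lower solution $\lH f$. The datum
$f$ is called \emph{resolutive} if they agree. Only in that case does the method
assign one solution to \eqref{pb}. For linear parabolic equations, continuous
functions are resolutive and the irregular boundary points form a semipolar set
\cite{Ba,W}. For nonlinear elliptic equations, resolutivity was proved by
Kilpel\"ainen \cite{K}, after \cite{GLM}; the Kellogg property follows from the
work of Hedberg and Wolff \cite{HW}; and invariance under changes on sets of
zero capacity is due to A.~Bj\"orn, J.~Bj\"orn and Shanmugalingam \cite{BBS}.

Perron's method for the evolution $p$-Laplacian was developed by Kilpel\"ainen
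and Lindqvist \cite{KL}, who obtained resolutivity in cylinders. Later work on
general domains \cite{BBGP,BBG} studies boundary regularity through the upper
and lower solutions separately. To the best of our knowledge, whether these two
always coincide for continuous data has remained open for $p\neq 2$.

We prove that they do, for every $p>1$ and every $\Theta$
(Theorem \ref{res}). We then establish the nonlinear parabolic Kellogg property
(Theorem \ref{kel}) and the invariance of Perron solutions under changes on sets
of zero capacity (Theorem \ref{inv}). Finally we show that \eqref{pb} has a
canonical solution for every diffuse measure (Theorem \ref{dif}). We do not
obtain a Wiener criterion, and we do not address the uniqueness question for
singular measures raised in \cite{Pe}.

The usual proofs do not apply here. The linear one writes $f$ as a difference of
supersolutions and adds the corresponding solutions. The elliptic one tests the
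equation with a difference of two solutions, which belongs to $W^{1,p}_0$. For
\eqref{pb}, the time derivative of $u-f$ may contain a measure on
$\partial\Theta$, and the energy of approximate solutions may concentrate there.
Our approach is to regard \eqref{pb} as a limit of problems in a large cylinder,
with right hand sides bounded in $L^1$. We then compare two \emph{differences}
of solutions, arranged so that the only term which can concentrate has a good
sign (Proposition \ref{key}). This step replaces the linear fact that a
potential has no positive harmonic minorant. The decomposition of measures from
\cite{DPP} supplies the notion of smallness in the Kellogg property.

Sections \ref{s2} and \ref{s3} collect what we need about capacity and about the
operator. Section \ref{s4} defines Perron solutions and states the results. The
approximating problems are studied in Section \ref{s5}, and resolutivity is
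proved in Section \ref{s6}. Sections \ref{s7}, \ref{s8} and \ref{s9} deal with
irregular points, sets of zero capacity and diffuse measures, in this order.

\section{Capacity and measures}\label{s2}

Let $N\ge1$ and $p>1$. After a translation in time we may fix a ball
$\Omega\subset\R^N$, a cylinder $Q=(0,T)\times\Omega$ and an open set $Q'$ with
\[
\overline\Theta\subset Q'\Subset Q .
\]
Points are written $z=(t,x)$, the symbol $\nabla$ denotes the gradient in $x$,
and $E_t=\{x:(t,x)\in E\}$. Set $V=W^{1,p}_0(\Omega)\cap L^2(\Omega)$ and
\[
W=\{v\in L^p(0,T;V):\ v_t\in L^{p'}(0,T;V')\},
\]
with its usual norm. The space $W$ embeds continuously in
$C([0,T];L^2(\Omega))$.

\begin{definition}[\cite{Pi,DPP}]
The \emph{parabolic capacity} of an open set $U\subset Q$ is
\[
\capp(U)=\inf\{\|\psi\|_W:\ \psi\ge\chi_U\text{ a.e. in }Q\}.
\]
For any $E\subset Q$, $\capp(E)$ is the infimum of $\capp(U)$ over the open sets
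$U\supset E$. We denote by $M_0(Q)$ the finite signed measures on $Q$ that
vanish on Borel sets of zero capacity.
\end{definition}

The capacity is monotone and subadditive. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{DPP}}]\label{dec}
Every $\nu\in M_0(Q)$ can be written, in the sense of distributions, as
\begin{equation}\label{form}
\nu=\gamma-\dive G+g_t ,
\end{equation}
with $\gamma\in L^1(Q)$, $G\in L^{p'}(Q)^N$ and $g\in L^p(0,T;V)$.
\end{theorem}

The form \eqref{form} can be localized, since for $\eta\in C_c^\infty(Q)$
\begin{equation}\label{loc}
\eta\nu=(\eta\gamma+G\cdot\nabla\eta-g\eta_t)-\dive(\eta G)+(\eta g)_t .
\end{equation}

For the heat equation, semipolar sets are not charged by measures with
continuous potentials. We take the corresponding property as a definition.

\begin{definition}
A nonnegative Radon measure $\nu$ on $Q$ is \emph{regular} if \eqref{form} holds
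with $\gamma\in L^1_{\rm loc}$, $G\in L^{p'}_{\rm loc}$,
$\nabla g\in L^p_{\rm loc}$ and $g$ \emph{continuous} in $Q$. A Borel set is
\emph{semipolar} if every regular measure vanishes on it.
\end{definition}

We write $C_r(z)=(t-r^p,t+r^p)\times B_r(x)$. We fix an even function
$\rho\in C_c^\infty(\R^{N+1})$, nonnegative, of integral one and positive on
$\overline{C_1(0)}$, and we put $\rho_r(t,x)=r^{-N-p}\rho(t/r^p,x/r)$.

\section{Assumptions and preliminary results}\label{s3}

Let $a:Q\times\R^N\to\R^N$ be a Carath\'eodory function. We assume that there
are $\alpha,\beta>0$ such that, for a.e. $z$ and all $\xi\ne\xi'$,
\begin{gather}
a(z,\xi)\cdot\xi\ge\alpha|\xi|^p,\qquad |a(z,\xi)|\le\beta|\xi|^{p-1},\label{a1}\\
(a(z,\xi)-a(z,\xi'))\cdot(\xi-\xi')>0 .\label{a2}
\end{gather}
We abbreviate $a(z,\nabla v)$ to $a(\nabla v)$. Until Section \ref{s9}, the
datum $\mu\in L^\infty(Q)$ is fixed, and
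\[
\LL v=v_t-\dive a(\nabla v)-\mu .
\]
A \emph{solution} in an open set is a continuous function $v$ with
$\nabla v\in L^p_{\rm loc}$ and $\LL v=0$ in the sense of distributions. Our
assumptions are preserved if $v$, $\mu$, $a(z,\xi)$ are replaced by $-v$,
$-\mu$, $-a(z,-\xi)$. Hence every one-sided statement below has a mirror image,
which we use without further proof.

We rely on three classical facts, valid for all $p>1$.

\smallskip
\noindent\textbf{(E)} \cite{L}. Let $b(z,\xi)$ be a Carath\'eodory field,
monotone in $\xi$, with $b(z,0)=0$. Suppose that
$|b|\le C(\kappa+|\xi|)^{p-1}$ and $b\cdot\xi\ge c|\xi|^p-C\kappa^p$ for some
nonnegative $\kappa\in L^p(Q)$. Let $F(z,s)$ be measurable in $z$, uniformly
Lipschitz and nonincreasing in $s$, with $F(\cdot,0)$ bounded. Then
$v_t-\dive b(z,\nabla v)=F(z,v)$ has a unique solution $v\in W\cap L^\infty(Q)$
with $v(0)=0$, and the comparison principle holds for this equation. This is
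what we mean by solving an equation \emph{in $Q$}.

\smallskip
\noindent\textbf{(H)} \cite[Chapters III, IV]{D}. If $v$ and $\LL v$ are bounded
and $\nabla v\in L^p_{\rm loc}$, then $v$ is locally H\"older continuous. The
estimate depends on $v$ only through the two bounds. We always use the
continuous representative.

\smallskip
\noindent\textbf{(D)} \cite[Chapters III, IV]{D}. In a cylinder
$(t_1,t_2)\times U\Subset Q$ with $U$ smooth, every continuous function on the
parabolic boundary is the trace of a solution that is continuous on the closed
cylinder.

\smallskip
We also use the embedding \cite[Chapter I]{D}
\begin{equation}\label{emb}
\iint|v|^q\le C\Big(\sup_t\int v^2\Big)^{p/N}\iint|\nabla v|^p,
\qquad q=\frac{p(N+2)}N,
\end{equation}
for functions that vanish on the lateral boundary. The next three lemmas are
standard, and we recall why they hold.

\begin{lemma}\label{comp}
Let $v_k$ be uniformly bounded on an open set $D\subset Q$, with
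$\nabla v_k\in L^p_{\rm loc}(D)$. Suppose that on each compact subset of $D$ the
functions $\LL v_k$ are uniformly bounded for large $k$. Then, along a
subsequence, $v_k\to v$ locally uniformly, $\nabla v_k\to\nabla v$ a.e., and
$\LL v_k\to\LL v$ in the sense of distributions.
\end{lemma}

\begin{proof}
By (H) a subsequence converges locally uniformly, and by Caccioppoli's
inequality its gradients are locally bounded in $L^p$. Test the equation for
$v_k-v_l$ with $\eta(v_k-v_l)$, where $0\le\eta\in C_c^\infty(D)$. This gives
\[
\iint\eta\,(a(\nabla v_k)-a(\nabla v_l))\cdot\nabla(v_k-v_l)
\le C\sup_{\operatorname{supp}\eta}|v_k-v_l| .
\]
By \eqref{a2} the gradients converge locally in measure, and Vitali's theorem
applies to $a(\nabla v_k)$.
\end{proof}

\begin{lemma}\label{energy}
Let $y$ be bounded on an open set $D$, with $\nabla y\in L^p_{\rm loc}(D)$, and
let $y_t\le\dive F$ in $D$ for some $F\in L^{p'}_{\rm loc}(D)^N$. If $y^+$ has
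compact support in $D$, then $\iint_{\{y>0\}}F\cdot\nabla y\le0$.
\end{lemma}

\begin{proof}
Mollify in time and test with $(y^\tau)^+$, where $y^\tau$ is the mollified
function. The term containing the time derivative vanishes. Let $\tau\to0$.
\end{proof}

The last lemma is of De Giorgi type. Its use for pointwise statements about
supersolutions goes back to Kuusi \cite{Ku}; see also \cite{Li}.

\begin{lemma}\label{DG}
Given $\Lambda,\eps>0$, there is $\delta>0$ with the following property. Let
$r\le1$ and $C_r=C_r(z)\subset Q$. Let $\nabla v\in L^p(C_r)$,
$\LL v\in L^\infty(C_r)$, $|v|\le\Lambda$ and $\LL v\le\Lambda$ in $C_r$. Then,
for every $c\in\R$,
\[
|\{v>c\}\cap C_r|\le\delta|C_r|\quad\Longrightarrow\quad
v\le c+\eps\ \text{ in }C_{r/2}.
\]
\end{lemma}

\begin{proof}
We may assume $|c|\le\Lambda$ and, by scaling, $r=1$. Put
$c_i=c+\eps(1-2^{-i})$, $r_i=(1+2^{-i})/2$ and
$Y_i=|\{v>c_i\}\cap C_{r_i}|$. Since $v$ is bounded, Caccioppoli's inequality
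bounds both energy terms of $(v-c_i)^+$, on a cylinder intermediate between
$C_{r_{i+1}}$ and $C_{r_i}$, by $C^{i+1}Y_i$. By \eqref{emb},
$Y_{i+1}\le C^{i+1}Y_i^{1+p/N}$, where $C$ depends only on $\Lambda$, $\eps$ and
the data. Thus $Y_i\to0$ if $Y_0$ is small enough.
\end{proof}

\section{Perron solutions and main results}\label{s4}

\begin{definition}
A function $v:\Theta\to(-\infty,+\infty]$ is \emph{superparabolic} if it is lower
semicontinuous, finite on a dense set, and has the following property. Whenever
$h$ is a solution in a cylinder $(t_1,t_2)\times U\Subset\Theta$, continuous on
its closure, and $h\le v$ on its parabolic boundary, then $h\le v$ in the
cylinder. \emph{Subparabolic} functions are defined symmetrically.

Let $f:\partial\Theta\to\R$ be bounded. An \emph{upper function} for $f$ is a
superparabolic function $v$, bounded from below, such that
\[
\liminf_{\Theta\ni z'\to z}v(z')\ge f(z)\qquad\text{for all }z\in\partial\Theta .
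\]
\emph{Lower functions} are defined symmetrically. We let $\uH f$ be the infimum
of the upper functions and $\lH f$ the supremum of the lower functions. If
$\uH f=\lH f$, then $f$ is \emph{resolutive} and the common value is denoted by
$Hf$.
\end{definition}

These are the usual notions; see \cite{KL,KKP,BBGP}. By the weak comparison
principle, a continuous $v$ with $\nabla v\in L^p_{\rm loc}$ and $\LL v\ge0$ is
superparabolic. By Dini's argument, so is a bounded increasing limit of such
functions. Since constants can be added to solutions,
\begin{equation}\label{lip}
|\uH f_1-\uH f_2|\le\sup|f_1-f_2|,\qquad |\lH f_1-\lH f_2|\le\sup|f_1-f_2| .
\end{equation}
The following comparison principle is well known. We include the proof because
of the generality of our assumptions.

\begin{lemma}\label{order}
For every bounded $f$ we have $\lH f\le\uH f$.
\end{lemma}

\begin{proof}
Let $\overline v$ be an upper function, $\underline v$ a lower function and
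$\eps>0$. The set $K=\{\underline v\ge\overline v+\eps\}$ is compact in
$\Theta$. Suppose that it is not empty, and let $t^*$ be its first time. Choose
a smooth open set $U\supset K_{t^*}$ and $\tau>0$ such that
$(t^*-\tau,t^*+\tau)\times U\Subset\Theta$ and the parabolic boundary $\Gamma$
of this cylinder misses $K$. By semicontinuity there are $\eps'<\eps$ and a
continuous $\phi$ with $\underline v\le\phi\le\overline v+\eps'$ on $\Gamma$.
Comparison with the solution given by (D) yields
$\underline v\le\overline v+\eps'$ in the cylinder, a contradiction.
\end{proof}

Our main result is the reverse inequality.

\begin{theorem}\label{res}
Assume \eqref{a1}--\eqref{a2}. Every $f\in C(\partial\Theta)$ is resolutive, and
$Hf$ is a solution in $\Theta$.

Moreover, let $\Theta_m\subset\Theta$ be open sets such that each compact subset
of $\Theta$ lies in $\Theta_m$ for all large $m$. If $f\in C(\overline\Theta)$,
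the Perron solutions in $\Theta_m$ with datum $f$ converge to $Hf$ locally
uniformly in $\Theta$.
\end{theorem}

A point $z\in\partial\Theta$ is \emph{regular} if $Hf(z')\to f(z)$ as $z'\to z$
for every $f\in C(\partial\Theta)$. Let $I$ be the set of the remaining,
\emph{irregular}, boundary points.

\begin{theorem}[Kellogg property]\label{kel}
The set $I$ is semipolar. In addition:
\begin{itemize}
\item[(i)] for a.e. $t$, the slice $I_t$ has zero Sobolev $p$-capacity in
$\R^N$, so it is empty if $p>N$;
\item[(ii)] $I_t$ has zero Lebesgue measure for all but countably many $t$.
\end{itemize}
\end{theorem}

\begin{remark}
In the definition of a regular measure, the continuity of $g$ cannot be relaxed
to boundedness. Every point of the open top $\{t_2\}\times B$ of a cylinder is
irregular, while $\delta_{t_2}\otimes dx=g_t$ with $g=\chi_{\{t>t_2\}}$. The
same example shows that $I$ may have positive parabolic capacity, and that
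exceptional times do occur in (i) and (ii).
\end{remark}

For $\varphi\in C_c^\infty(Q)$ let
\[
[\varphi]=\|\varphi\|_{L^\infty(Q)}+\|\nabla\varphi\|_{L^p(Q)}
+\|\varphi_t\|_{L^{p'}(0,T;W^{-1,p'}(\Omega))+L^1(Q)} .
\]
We say that a bounded function $f$ on $\partial\Theta$ has \emph{finite energy}
if there are $\varphi_n\in C_c^\infty(Q)$ such that $\sup_n[\varphi_n]<\infty$
and
\begin{equation}\label{incap}
\capp\big(\{z\in\partial\Theta:|\varphi_n(z)-f(z)|>\eps\}\big)\to0
\qquad\text{for every }\eps>0 .
\end{equation}
The quasi-continuous representatives of \cite[Section 5]{Pe} are obtained as
limits of this kind, so their restrictions to $\partial\Theta$ are examples.

\begin{theorem}\label{inv}
Let $f$ be a uniform limit of functions of finite energy; for instance, let $f$
be continuous. Then $f$ is resolutive. Every bounded function $\tilde f$ that
agrees with $f$ outside a set of zero capacity is also resolutive, and
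$H\tilde f=Hf$.
\end{theorem}

\begin{corollary}\label{uniq}
Let $f\in C(\partial\Theta)$. If a bounded solution $u$ in $\Theta$ tends to
$f(z)$ at every $z\in\partial\Theta$ outside a set of zero capacity, then
$u=Hf$.
\end{corollary}

In the last statement we write $H(f,\mu)$ to display the right hand side.

\begin{theorem}\label{dif}
Let $f\in C(\partial\Theta)$ and let $\mu\in M_0(Q)$ be concentrated on
$\Theta$. As $r\to0$, the functions $H(f,\mu*\rho_r)$ converge in $L^1(\Theta)$.
The limit, denoted by $H(f,\mu)$, does not depend on $\rho$ and is the Perron
solution when $\mu$ is a bounded function. Furthermore,
\begin{equation}\label{contr}
\|H(f_1,\mu_1)-H(f_2,\mu_2)\|_{L^1(\Theta)}
\le|\Theta|\sup|f_1-f_2|+T\,|\mu_1-\mu_2|(\Theta).
\end{equation}
\end{theorem}

\section{Approximating problems: estimates and compactness}\label{s5}

Call $f$ \emph{admissible} if it solves $\LL f=h$ in $Q$, in the sense of (E),
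for some $h\in L^\infty(Q)$. This class does not depend on $\mu$, and by (H) its
elements are continuous in $Q$. Smooth functions need not be admissible, so we
begin with a density result.

\begin{lemma}\label{dense}
Every $\varphi\in C_c^\infty(Q)$ is a uniform limit of admissible functions.
\end{lemma}

\begin{proof}
Let $f_n$ solve $\LL f_n=n(\varphi-f_n)$ in $Q$. It is admissible, and
$y=f_n-\varphi$ satisfies
\[
y_t-\dive a(\nabla y+\nabla\varphi)+ny=\mu-\varphi_t .
\]
Fix $\eps>0$ and let $n\eps\ge\|\mu-\varphi_t\|_\infty$. For $l\ge\eps$ we test
with $(y-l)^+$. The right hand side is absorbed by the term $nl(y-l)^+$, and we
obtain
\[
\sup_t\int_\Omega((y-l)^+)^2+\iint_Q|\nabla(y-l)^+|^p+n\iint_Q((y-l)^+)^2
\le C\,|\{y>l\}|,
\]
with $C$ independent of $n$ and $l$. Taking $l=\eps$ gives
$|\{y>2\eps\}|\le C/(n\eps^2)$. By \eqref{emb},
\[
(l'-l)^q\,|\{y>l'\}|\le C\,|\{y>l\}|^{1+p/N}\qquad\text{for }l'>l\ge\eps .
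\]
Stampacchia's lemma yields $y\le2\eps+C|\{y>2\eps\}|^{p/(Nq)}$, which is at most
$3\eps$ for large $n$. The lower bound is symmetric.
\end{proof}

From now on $f$ is admissible and $M=\|\LL f\|_\infty$, unless we say otherwise.
Let
\[
O_k=\{z\in Q:\ \dist(z,Q\setminus\Theta)<1/k\},\qquad \chi_k=\chi_{O_k}.
\]
Then $\Theta\setminus O_k$ is compact, and these sets exhaust $\Theta$. We impose
the boundary condition by penalization on $O_k$. Given $n>0$, let $\uw$, $u$ and
$\lw$ be the solutions in $Q$ of
\begin{equation}\label{pen}
\LL v+n\chi_k(v-f)=\theta
\end{equation}
with $\theta=M$, $\theta=0$ and $\theta=-M$, respectively.

\begin{lemma}\label{est}
We have
\begin{equation}\label{ord}
f-2MT\le\lw\le f\le\uw\le f+2MT,\qquad \lw\le u\le\uw .
\end{equation}
Each of the three functions $v=\uw,u,\lw$ satisfies
\begin{equation}\label{bounds}
\iint_Q|\nabla v|^p+n\iint_{O_k}|v-f|\le C,
\end{equation}
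with $C$ independent of $k$ and $n$. For each $k$, if $n$ is large enough, then
\begin{equation}\label{close}
|v-f|\le1/k\qquad\text{in }O_{2k}\cap Q' .
\end{equation}
\end{lemma}

\begin{proof}
Comparison with $f$ and with $f\pm2Mt$, and between the three problems, gives
\eqref{ord}. The function $y=v-f$ satisfies
\begin{equation}\label{eqy}
y_t-\dive\big(a(\nabla v)-a(\nabla f)\big)+n\chi_k y=\theta-\LL f .
\end{equation}
Testing with $y$ bounds the first term in \eqref{bounds}. Testing with Lipschitz
approximations of $\operatorname{sign}y$ bounds the second.

It is enough to prove \eqref{close} for $\uw$, which satisfies $\LL\uw\le M$.
Choose $r$ so small that, for all $z\in O_{2k}\cap Q'$, we have
$C_r(z)\subset O_k$ and the oscillation of $f$ on $C_r(z)$ is at most $1/(4k)$.
By \eqref{bounds},
\[
\big|\{\uw>f(z)+\tfrac1{2k}\}\cap C_r(z)\big|
\le\big|\{\uw-f>\tfrac1{4k}\}\cap O_k\big|\le Ck/n .
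\]
For large $n$, Lemma \ref{DG} gives $\uw(z)\le f(z)+1/k$.
\end{proof}

Fix any $n_k\ge k$ for which \eqref{close} holds, and denote the corresponding
solutions by $\uw_k$, $u_k$ and $\lw_k$. On each compact subset of $\Theta$ the
penalization vanishes for large $k$. Lemma \ref{comp} therefore provides a
subsequence along which
\begin{equation}\label{lim}
\uw_k\to\uw,\qquad u_k\to u,\qquad \lw_k\to\lw
\end{equation}
locally uniformly in $\Theta$, with a.e. convergence of the gradients. From here
on $\uw$, $u$ and $\lw$ denote these limits, and $k$ runs along this
subsequence. The limits are bounded, their gradients are in $L^p(\Theta)$, and
\[
\LL\uw=M,\qquad \LL u=0,\qquad \LL\lw=-M,\qquad \lw\le u\le\uw
\qquad\text{in }\Theta .
\]

\section{Resolutivity of continuous functions}\label{s6}

The central step is the following maximality property of $u$.

\begin{proposition}\label{key}
Let $v$ be a bounded solution in $\Theta$ with $\nabla v\in L^p(\Theta)$. If
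$v\le\uw$, then $v\le u$.
\end{proposition}

\begin{proof}
Consider the nonnegative differences
\[
d=\uw-v,\qquad d_k=\uw_k-u_k,
\]
and the fluxes $D=a(\nabla\uw)-a(\nabla v)$ and
$D_k=a(\nabla\uw_k)-a(\nabla u_k)$. In $\Theta$,
\[
d_t-\dive D=M,\qquad (d_k)_t-\dive D_k=M-n_k\chi_k d_k\le M .
\]
Hence $e_k=d_k-d-2/k$ satisfies $(e_k)_t\le\dive(D_k-D)$. By \eqref{close} and
$d\ge0$, we have $e_k\le0$ in $O_{2k}\cap\Theta$, so $e_k^+$ has compact support
in $\Theta$. Lemma \ref{energy} gives
\begin{equation}\label{X}
\iint_\Theta X_k\le0,\qquad\text{where }
X_k=\chi_{\{e_k>0\}}\,(D_k-D)\cdot(\nabla d_k-\nabla d).
\end{equation}

The products $D_k\cdot\nabla d_k$ may concentrate at $\partial\Theta$, but they
are nonnegative by \eqref{a2}. So is $D\cdot\nabla d$. Therefore
\[
X_k\ge-Y_k,\qquad Y_k=|D_k|\,|\nabla d|+|D|\,|\nabla d_k| .
\]
Here $D_k$ and $\nabla d_k$ are bounded in $L^{p'}(\Theta)$ and $L^p(\Theta)$,
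while $\nabla d\in L^p(\Theta)$ and $D\in L^{p'}(\Theta)$ are fixed. Thus $Y_k$
is equi-integrable. It converges a.e., and hence in $L^1(\Theta)$.

The function $\uw$ cancels in the limit. Indeed, a.e. in $\Theta$,
\[
e_k\to v-u,\qquad \nabla d_k-\nabla d\to\nabla(v-u),\qquad
D_k-D\to a(\nabla v)-a(\nabla u).
\]
Consequently
$\liminf X_k\ge\chi_{\{v>u\}}(a(\nabla v)-a(\nabla u))\cdot\nabla(v-u)$ a.e.
Fatou's lemma applied to $X_k+Y_k$, together with \eqref{X}, gives
\[
\iint_{\{v>u\}}(a(\nabla v)-a(\nabla u))\cdot\nabla(v-u)\le0 .
\]
By \eqref{a2}, $\nabla(v-u)^+=0$ a.e. in $\Theta$.

Finally, extend $e_k^+$ by zero to $Q$. These functions are bounded in
$L^p(0,T;W^{1,p}_0(\Omega))$ and converge a.e. to $(v-u)^+\chi_\Theta$, which
therefore belongs to the same space. Its gradient vanishes a.e. in $\Theta$, as
just shown, and a.e. in $Q\setminus\Theta$, where the function is zero.
Poincar\'e's inequality gives $(v-u)^+=0$.
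\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
\emph{Step 1: upper functions.} Let $f$ be admissible. Let $v_{j,k}$ be the
solution in $Q$ of
\begin{equation}\label{vjk}
\LL v+n_k\chi_k(v-f)=n_j\chi_j(f-v)^+ .
\end{equation}
Since $\uw_k\ge f$ and $M\ge0$, the function $\uw_k$ is a supersolution of
\eqref{vjk}. Since $\lw_j\le f$, we have
\[
\LL\lw_j+n_k\chi_k(\lw_j-f)\le-M+n_j\chi_j(f-\lw_j)\le n_j\chi_j(f-\lw_j)^+,
\]
so $\lw_j$ is a subsolution. Hence $\lw_j\le v_{j,k}\le\uw_k$. Subtract the
equation of $f$ from \eqref{vjk} and test with $v_{j,k}-f$. Both penalization
terms have the good sign, so $\|\nabla v_{j,k}\|_{L^p(Q)}\le C$ with $C$
independent of $j$ and $k$.

Let $k\to\infty$ along a further subsequence, with $j$ fixed. By Lemma
\ref{comp} we get a continuous function $v_j$ on $\Theta$ such that
\begin{equation}\label{vj}
\LL v_j=n_j\chi_j(f-v_j)^+\ge0,\qquad \lw_j\le v_j\le\uw,\qquad
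\|\nabla v_j\|_{L^p(\Theta)}\le C .
\end{equation}
By \eqref{close}, $v_j\ge f-1/j$ in $O_{2j}\cap\Theta$. Thus $v_j+1/j$ is an
upper function for $f$.

\emph{Step 2: admissible data.} By \eqref{vj} and Lemma \ref{comp}, a
subsequence of $v_j$ converges locally uniformly to a bounded solution $v\le\uw$
with $\nabla v\in L^p(\Theta)$. Step 1 and Proposition \ref{key} give
\[
\uH f\le v\le u .
\]
The mirror argument, with $\lw$ in place of $\uw$ and the same $u$, gives
$\lH f\ge u$. By Lemma \ref{order},
\begin{equation}\label{Hu}
\uH f=\lH f=u=v .
\end{equation}

If $\Theta_m$ contains the compact set $\Theta\setminus O_{2j}$, then
$\partial\Theta_m\subset O_{2j}$, and $v_j+1/j$ is an upper function for $f$ in
$\Theta_m$. As $v_j\to Hf$ locally uniformly along a subsequence, this bound and
its mirror image prove the assertion about $\Theta_m$.

\emph{Step 3: continuous data.} By Lemma \ref{dense}, admissible functions are
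dense in $C(\overline\Theta)$ and in $C(\partial\Theta)$. Both assertions pass
to uniform limits by \eqref{lip}, and $Hf$ is a solution by Lemma \ref{comp}.
\end{proof}

\begin{remark}\label{whole}
By \eqref{Hu} the limit $u$ in \eqref{lim} is always $Hf$. Hence the whole
sequence $u_k$ converges to $Hf$, for every sufficiently large choice of $n_k$.
\end{remark}

\section{Irregular boundary points}\label{s7}

Let $f$ be admissible and put $y_k=\uw_k-f$. By \eqref{ord}, \eqref{bounds} and
\eqref{lim}, we have $0\le y_k\le2MT$ and
\[
y_k\to y:=(\uw-f)\chi_\Theta\qquad\text{in }L^1(Q).
\]

\begin{lemma}\label{point}
If $z_0\in\partial\Theta$ and $\liminf_{r\to0}\,(y*\rho_r)(z_0)=0$, then
$\limsup_{z\to z_0}Hf(z)\le f(z_0)$.
\end{lemma}

\begin{proof}
Fix $\eps>0$, and let $\delta$ be given by Lemma \ref{DG} for the functions
$\uw_k$, which are uniformly bounded and satisfy $\LL\uw_k\le M$. The average of
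$y$ over $C_r=C_r(z_0)$ is at most $C\,(y*\rho_r)(z_0)$. So there is $r$ such
that this average is less than $\eps\delta$ and $f\le f(z_0)+\eps$ on $C_r$. For
large $k$ the average of $y_k$ is also less than $\eps\delta$, whence
\[
|\{\uw_k>f(z_0)+2\eps\}\cap C_r|\le\delta|C_r| .
\]
Thus $\uw_k\le f(z_0)+3\eps$ in $C_{r/2}$. Letting $k\to\infty$, we get
$Hf\le\uw\le f(z_0)+3\eps$ in $C_{r/2}\cap\Theta$.
\end{proof}

\begin{lemma}\label{mean}
If $\nu$ is a regular measure, then
$\int_{\partial\Theta}y*\rho_r\,d\nu\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose $\eta\in C_c^\infty(Q')$ with $0\le\eta\le1$, $\eta=1$ on
$\partial\Theta$ and $\int_\Theta\eta\,d\nu\le\eps$. By \eqref{loc} we may write
\[
\sigma:=\eta\nu=\gamma-\dive G+g_t ,
\]
where $\gamma\in L^1$, $G\in L^{p'}$ and $g$ have compact support in $Q'$, $g$
is continuous and $\nabla g\in L^p$. A subscript $r$ or $s$ will denote
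convolution with $\rho_r$ or $\rho_s$.

By \eqref{eqy} and \eqref{bounds}, $(y_k)_t=\dive F_k+m_k$, where
\[
\|\nabla y_k\|_{L^p(Q)}+\|F_k\|_{L^{p'}(Q)}+\|m_k\|_{L^1(Q)}\le C .
\]
For small $r$, integration by parts gives
\[
\iint_Qy_k\sigma_r=\iint_Q\big(y_k\gamma_r+G_r\cdot\nabla y_k
+F_k\cdot\nabla g_r-m_kg_r\big).
\]
Subtract the same identity with $s$ in place of $r$, and let $s\to0$. Since
$y_k$ is continuous, we find
\[
\Big|\int_Qy_k*\rho_r\,d\sigma-\int_Qy_k\,d\sigma\Big|\le\omega(r),
\]
where
\[
\omega(r)=C\big(\|\gamma_r-\gamma\|_{1}+\|G_r-G\|_{p'}
+\|\nabla g_r-\nabla g\|_{p}+\|g_r-g\|_\infty\big).
\]
This quantity does not depend on $k$, and it tends to zero because $g$ is
continuous. By \eqref{close}, $y_k\le1/k$ on $Q'\setminus\Theta$, so
$\limsup_k\int y_k\,d\sigma\le2MT\eps$. Letting $k\to\infty$ with $r$ fixed, we
obtain
\[
\int_{\partial\Theta}y*\rho_r\,d\nu\le\int_Qy*\rho_r\,d\sigma
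\le2MT\eps+\omega(r).
\]
Now let $r\to0$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kel}]
Take a countable family of admissible functions that is dense in
$C(\partial\Theta)$. By \eqref{lip}, $I$ is the union, over $f$ in this family,
of the Borel sets
\[
I^+_f=\Big\{z\in\partial\Theta:\ \limsup_{z'\to z}Hf(z')>f(z)\Big\}
\]
and of their mirror images. If $\nu$ is regular, then Lemma \ref{mean}, Fatou's
lemma and Lemma \ref{point} give $\nu(I_f^+)=0$. Hence $I$ is semipolar.

To prove (i), note that the functions $(y_k-1/k)^+\chi_\Theta$ have compact
support in $\Theta$, are bounded in $L^p(0,T;W^{1,p}_0(\Omega))$ and converge to
$y$ in $L^1(Q)$. By Mazur's lemma, $y(t)\in W^{1,p}_0(\Theta_t)$ for a.e. $t$.
For such $t$, the quasi-continuous representative of $y(t)$ vanishes
quasi-everywhere outside $\Theta_t$ (see \cite[Chapter 4]{HKM}). On the other
hand, $y*\rho_r\to y$ in $L^p(0,T;W^{1,p}(\R^N))$. Choose $r_i\to0$ so that the
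norms of $y*\rho_{r_i}-y$ in this space are summable. For a.e. $t$ the functions
$(y*\rho_{r_i})(t)$ then converge quasi-everywhere to that representative. By
Lemma \ref{point}, the slice of $I_f^+$ at time $t$ has zero $p$-capacity.

To prove (ii), suppose that the Borel set $\{t:|I_t|>0\}$ is uncountable. Then
it carries a probability measure $\lambda$ without atoms. The measure
$\lambda\otimes dx$ equals $g_t$ with $g(t,x)=\lambda((0,t])$, so it is regular.
It charges $I$, which is impossible.
\end{proof}

\section{Sets of zero capacity}\label{s8}

Throughout this section we fix $z_0\in\Theta$ and an open ball $B\Subset\Theta$
centred at $z_0$. Let $\mathcal S_\Lambda$ be the class of continuous functions
$v$ on $\Theta$ such that
\[
|v|\le\Lambda,\qquad \|\nabla v\|_{L^p(\Theta)}\le\Lambda,\qquad
0\le\LL v\in L^\infty(\Theta),\qquad \LL v=0\ \text{ in }B .
\]
We first show that nearly optimal upper functions can be chosen with controlled
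energy.

\begin{lemma}\label{upper}
For every $\Lambda_0$ there is $\Lambda$ with the following property. If
$\varphi\in C_c^\infty(Q)$, $[\varphi]\le\Lambda_0$ and $\eps>0$, there is
$v\in\mathcal S_\Lambda$ such that $v\ge\varphi-3\eps$ near $\partial\Theta$ and
$v(z_0)\le H\varphi(z_0)+3\eps$.
\end{lemma}

\begin{proof}
Take an admissible $f$ with $|f-\varphi|\le\eps$, and let $n_k$, $v_{j,k}$ and
$v_j$ be as in Section \ref{s6}. Let $\tilde v_{j,k}$ solve \eqref{vjk} with
$\varphi$ in place of $f$. By comparison,
\[
|\tilde v_{j,k}-v_{j,k}|\le\eps,\qquad
|\tilde v_{j,k}|\le\|\varphi\|_\infty+T\|\mu\|_\infty .
\]
Testing with $\tilde v_{j,k}-\varphi$ gives
\[
\iint_Qa(\nabla\tilde v_{j,k})\cdot\nabla(\tilde v_{j,k}-\varphi)
\le\iint_Q(\mu-\varphi_t)(\tilde v_{j,k}-\varphi).
\]
Hence $\|\nabla\tilde v_{j,k}\|_p$ is bounded in terms of $\Lambda_0$ and the
data only. Let $\tilde v_j$ be a limit as $k\to\infty$, along a subsequence of
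the one defining $v_j$. Then $|\tilde v_j-v_j|\le\eps$ and
$\LL\tilde v_j=n_j\chi_j(\varphi-\tilde v_j)^+$. By \eqref{Hu}, we can choose
$j\ge1/\eps$ with $B\cap O_j=\emptyset$ and $v_j(z_0)\le Hf(z_0)+\eps$. The
function $v=\tilde v_j$ has the required properties.
\end{proof}

Next we raise such a function on a set of small capacity.

\begin{lemma}\label{lift}
Given $\Lambda,\eps>0$, there is $\delta>0$ with the following property. If
$v\in\mathcal S_\Lambda$ and $U\subset Q\setminus\overline B$ is open with
$\capp(U)<\delta$, there is a bounded superparabolic function $w\ge v$ such that
$w=v+\Lambda$ in $U\cap\Theta$ and $w(z_0)\le v(z_0)+\eps$.
\end{lemma}

\begin{proof}
Let $\zeta=\nabla v$ in $\Theta$ and $\zeta=0$ in $Q\setminus\Theta$. The field
\[
b(z,\xi)=a(z,\zeta(z)+\xi)-a(z,\zeta(z))
\]
satisfies the assumptions of (E) with $\kappa=|\zeta|$. Let $y_n$ solve in $Q$
\[
(y_n)_t-\dive b(z,\nabla y_n)=n\chi_U(\Lambda-y_n)^+ .
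\]
By comparison, $0\le y_n\le y_{n+1}\le\Lambda$. In $\Theta$ the function
$w_n=v+y_n$ satisfies $\LL w_n=\LL v+n\chi_U(\Lambda-y_n)\ge0$, and it is
continuous by (H). Hence $w=\lim w_n$ is superparabolic, and $w\ge v$.

Let $\delta\le1$, and choose $\psi\ge\chi_U$ with $\|\psi\|_W\le\delta$. We test
the equation with $y_n-\Lambda\psi$. Since
$y_n-\Lambda\psi\le y_n-\Lambda$ on $U$, we obtain
\begin{multline*}
\sup_t\int_\Omega(y_n-\Lambda\psi)^2+\iint_Qb(z,\nabla y_n)\cdot\nabla y_n
+n\iint_U(\Lambda-y_n)^2\\
\le C\delta\big(1+\|\nabla y_n\|_p+\|\nabla y_n\|_p^{p-1}\big),
\end{multline*}
where $C$ depends only on $\Lambda$ and the data. The coercivity of $b$ first
gives $\|\nabla y_n\|_p\le C$. Since $b\cdot\xi\ge0$, it follows that
\[
\|y_n\|_{L^2(Q)}^2+n\iint_U(\Lambda-y_n)^2\le C\delta .
\]

In particular $w_n\to v+\Lambda$ in $L^2(U\cap\Theta)$. As $v$ is continuous and
$\LL w_n\ge0$, the mirror image of Lemma \ref{DG} shows that the convergence
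holds at every point of $U\cap\Theta$.

In $B$, both $v$ and $w_n$ are solutions bounded by $2\Lambda$. By (H) they have
a common modulus of continuity at $z_0$, depending only on $\Lambda$, $B$ and
the data. Since $\|w_n-v\|_{L^2(B)}^2\le C\delta$, we get
$w_n(z_0)\le v(z_0)+\eps$ for all $n$ if $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let first $f$ have finite energy, with $\varphi_n$ as in \eqref{incap}. Take
$\Lambda$ from Lemma \ref{upper} for $\Lambda_0=\sup_n[\varphi_n]$, and increase
it so that $|f-\varphi_n|\le\Lambda$ on $\partial\Theta$. Fix $\eps>0$ and take
$\delta$ from Lemma \ref{lift}. For large $n$, the set
$\{z\in\partial\Theta:|\varphi_n-f|>\eps\}$ lies in an open set
$U\subset Q\setminus\overline B$ with $\capp(U)<\delta$.

Apply Lemma \ref{upper} to $\varphi_n$, and then Lemma \ref{lift} to the
resulting $v$. At a boundary point in $U$ we have
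$\liminf w\ge\varphi_n-3\eps+\Lambda\ge f-3\eps$. At any other boundary point,
$\liminf w\ge\varphi_n-3\eps\ge f-4\eps$. Thus $w+4\eps$ is an upper function
for $f$, and
\[
\uH f(z_0)\le H\varphi_n(z_0)+8\eps\qquad\text{for all large }n .
\]
With the mirror inequality and Lemma \ref{order}, this shows that
\[
\uH f(z_0)=\lH f(z_0)=\lim_nH\varphi_n(z_0).
\]
Since $z_0$ is arbitrary, $f$ is resolutive. The same sequence $\varphi_n$
satisfies \eqref{incap} for any bounded $\tilde f$ that agrees with $f$ outside
a set of zero capacity. Hence $\tilde f$ is resolutive and $H\tilde f=Hf$.

If $f$ is a uniform limit of functions $f_i$ of finite energy, we apply this to
$f_i$ and to $f_i+\tilde f-f$, and we use \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniq}]
Let $E$ be the exceptional set. Define $f_\pm=f$ on $\partial\Theta\setminus E$
and $f_\pm=\pm\sup|u|$ on $E$. Then $u$ is an upper function for $f_-$ and a
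lower function for $f_+$. By Theorem \ref{inv}, $Hf=Hf_-\le u\le Hf_+=Hf$.
\end{proof}

\section{Diffuse measures as data}\label{s9}

\begin{proof}[Proof of Theorem \ref{dif}]
\emph{Step 1: bounded data.} Let $f$ be admissible, and let $\mu_1,\mu_2$ be
bounded functions. We may assume that they vanish outside $\Theta$, since this
does not affect the Perron solutions. By Remark \ref{whole}, $H(f,\mu_1)$ and
$H(f,\mu_2)$ are limits of solutions of \eqref{pen} with $\theta=0$ and a common
choice of $n_k$. Test the difference of these equations with approximations of
the sign of the difference of the solutions, and let $k\to\infty$. We obtain
\[
\|H(f,\mu_1)-H(f,\mu_2)\|_{L^1(\Theta)}\le T\|\mu_1-\mu_2\|_{L^1(\Theta)} .
\]
With \eqref{lip} and Lemma \ref{dense}, this proves \eqref{contr} for continuous
boundary data and bounded right hand sides.

\emph{Step 2: reduction.} Let $\mu\in M_0(Q)$ be concentrated on $\Theta$, and
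let $\eps>0$. Choose $\eta\in C_c^\infty(\Theta)$ such that $(1-\eta)\mu$ has
total variation at most $\eps$. Decompose $\eta\mu$ by Theorem \ref{dec} and
\eqref{loc}, and truncate the $L^1$ term. This gives a measure
\[
\sigma=\gamma-\dive G+g_t,\qquad |\mu-\sigma|(Q)\le2\eps,
\]
where $\gamma\in L^\infty$, $G\in L^{p'}$ and $g\in L^p(0,T;V)$ have compact
support in $\Theta$. Convolution does not increase the total variation. By Step
1, it is therefore enough to prove that $H(f,\sigma_r)$ is Cauchy in
$L^1(\Theta)$ for admissible $f$. As before, a subscript $r$ denotes convolution
with $\rho_r$.

\emph{Step 3: an estimate uniform in the penalization.} Let $u^r$ be the
solution in $Q$ of
\[
v_t-\dive a(\nabla v)+n\chi_k(v-f)=\sigma_r .
\]
We take $r$ small and $k$ large, so that $\chi_kg_r=0$. Put
$h=f_t-\dive a(\nabla f)$, a bounded function, and $y^r=u^r-g_r-f$. Then
\[
y^r_t-\dive\big(a(\nabla u^r)-a(\nabla f)\big)+n\chi_ky^r
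=\gamma_r-h-\dive G_r .
\]
Testing with $y^r$ bounds $\nabla u^r$ and $\nabla y^r$ in $L^p(Q)$, uniformly
in $r$, $k$ and $n$. Now subtract the equations for $y^r$ and $y^s$, and test
with $y^r-y^s=(u^r-u^s)-(g_r-g_s)$. By \eqref{a2} and Poincar\'e's inequality,
\[
\sup_t\int_\Omega|y^r-y^s|^2\le
C\big(\|\nabla g_r-\nabla g_s\|_p+\|G_r-G_s\|_{p'}
+\|\gamma_r-\gamma_s\|_{p'}\big).
\]
Hence $\|u^r-u^s\|_{L^1(Q)}\to0$ as $r,s\to0$, uniformly in $k$ and $n$. By
Remark \ref{whole}, $H(f,\sigma_r)$ is Cauchy in $L^1(\Theta)$.

The same computation applies if two different kernels are used for $r$ and $s$,
so the limit does not depend on $\rho$. The remaining assertions follow from
Step 1 by passing to the limit.
\end{proof}

\begin{remark}
In the setting of \cite{Pe}, where $f=0$ and $p>(2N+1)/(N+1)$, the function
$H(0,\mu)$ solves the equation in $\Theta$ in the sense of distributions.
Indeed, the penalization terms are bounded in $L^1(Q)$ by $|\mu|(\Theta)$. A
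diagonal sequence of penalized solutions thus has right hand sides that are
bounded in $L^1(Q)$ and converge to $\mu$ in $\mathcal D'(\Theta)$, and the
compactness theorem of \cite{BDGO} applies.
\end{remark}

\end{document}
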